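\documentclass{article}
\usepackage{amsmath,amssymb,color,framed}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\definecolor{shadecolor}{rgb}{0.94,0.94,0.87}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\MM{\mathfrak M}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\la{\lambda}
\def\s{\sigma}
\def\pa{\partial}
\def\db{\overline\partial}
\def\ov{\overline}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\eps{\varepsilon}
\def\1{\mathbf 1}
\def\QED{ {\bf Q.E.D.}\par\vskip 6pt}

\begin{document}

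\begin{center}
{\Large\bf Hankel operators, scale-invariant decay and the modified KdV equation with measures as initial data}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We compare the Riemann--Hilbert problem of the Zakharov--Shabat system at time $t$ with the one at time zero along the rays of the linear flow. The discrepancy is controlled by the contractivity of a Hankel operator in the defocusing case, and by unitarity in the focusing one. We give two applications. The first is the $L^1\to L^\infty$ dispersive estimate for the cubic Schr\"odinger and modified KdV equations, with a constant depending only on the $L^1$ norm of the datum. It holds for all data in the defocusing case and below the sharp threshold $\pi/2$ in the focusing case. The second is global existence, uniqueness and continuous dependence for the real modified KdV equation in the scaling-critical class of finite measures, without smallness. In the focusing case a solution exists if and only if every atom is smaller than $\pi/2$ in modulus.
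\end{abstract}

\tableofcontents

\section{Introduction and results}

The goal of this paper is to solve the modified KdV equation
\begin{equation}
u_t+u_{xxx}=6\nu|u|^2u_x\qquad(d=3)\label{mkdv}
\end{equation}
when the initial datum is a finite real measure on the line. The main estimate applies equally to the cubic Schr\"odinger equation
\begin{equation}
iu_t+u_{xx}=2\nu|u|^2u\qquad(d=2).\label{nls}
\end{equation}
Here $\nu=1$ is the defocusing case, $\nu=-1$ the focusing one, and $d$ is the order of the equation. Both equations are invariant under
\begin{equation}
u(x,t)\longmapsto h\,u(hx,h^dt),\qquad h>0.\label{scaling}
\end{equation}
This transformation preserves $M:=\|u_0\|_{L^1}$, where $u_0=u(\cdot,0)$. Thus $L^1$ and the space of finite measures are {\em critical}.

For (\ref{mkdv}) the Cauchy problem is well understood short of the critical scale. After the $H^{1/4}$ theory of \cite{KPV93}, Gr\"unrock and Vega \cite{GV} proved local well-posedness in a family of Fourier--Lebesgue spaces. The critical endpoint of that family, which contains the finite measures, was left open. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved global well-posedness in $H^s$ for $s>-\frac12$; this range is optimal and just misses the Dirac mass. At the critical scale one has the self-similar solutions of Perelman and Vega \cite{PV}, and the results of \cite{CCV,CC} on the dynamics near one such solution and on its perturbation by more regular data. To our knowledge no existence and uniqueness theorem was available for general data in $L^1$, even small ones.

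The situation is similar for decay. The linear flows satisfy $\|u(t)\|_\infty\le CM|t|^{-1/d}$, whereas the nonlinear results require weighted norms of the datum \cite{DZ93,HN,DZ03,CP,CL}. Estimates involving only scale-invariant norms are known for short-range nonlinearities \cite{FKVZ}, but the cubic one is of long range. In fact there are smooth $L^1$ data for (\ref{nls}) for which the usual modified scattering fails \cite{Chen}.

Our starting point is an argument of Bertola and Cafasso \cite{BC}. They relate a Riemann--Hilbert problem to a convolution (Hankel) operator on a half-line, and they deduce that certain solutions of the noncommutative Painlev\'e II equation have no real poles because this operator is a compression of a contraction. In the scalar case these solutions include the profiles of the defocusing solutions of (\ref{mkdv}) issuing from {\em one} Dirac mass. The norm bound ignores the smoothness and the decay of the symbol, so it survives for arbitrary data (Section \ref{sec2}). What is lost is the possibility of moving the symbol to contours on which it decays, and with it the control of the Fredholm determinant.

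We replace the deformation of contours by the following device. Let $\Gamma(x,t,\la)$ be the matrix of Jost solutions, and let $y(\xi)$ be the starting point of the linear ray of spectral parameter $\xi={\rm Re}\,\la$ that reaches $(x,t)$. Up to a conjugation, $\Gamma(y(\xi),0,\la)$ has the same jump as $\Gamma(x,t,\la)$. It is not holomorphic, but near the real axis its $\db$-derivative has total mass at most $CM$. This error need not be small, because the Hankel operator is a strict contraction whatever the size of $M$ (Thm. \ref{thmdef}). In the focusing case unitarity plays the same role, even in the presence of solitons and spectral singularities (Thm. \ref{thmfoc}). The function $u$ and its primitive are then recovered as residues (Section \ref{sec4}).

The last part of the paper contains the applications. The first one (Thm. \ref{thmdecay}) is the estimate
\begin{equation}
\|u(t)\|_{L^\infty}\le C(M)\,M\,|t|^{-1/d}\label{decay}
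\end{equation}
for both equations. It holds for every $M$ if $\nu=1$ and for $M<\pi/2$ if $\nu=-1$.

The second one (Thm. \ref{thmmain}) concerns the real equation (\ref{mkdv}) with a finite measure $\mu$ as datum, in the scale-invariant class
\[
u=w_x,\qquad \sup_{0<t\le T}\big(\|w(t)\|_\infty+t^{1/3}\|u(t)\|_\infty\big)<\infty .
\]
If $\nu=1$ there is a {\bf unique global solution for every $\mu$}, and it depends continuously on $\mu$ in a weak topology. If $\nu=-1$ the same holds provided that every atom of $\mu$ is smaller than $\pi/2$ in modulus, the total variation being arbitrary; otherwise there is no solution. Uniqueness holds among all distributional solutions in this class, not only among limits of smooth ones. As a consequence, the Painlev\'e II asymptotics of \cite{DZ93,CL} hold, to leading order, with no moment condition on the datum (Cor. \ref{corPII}).

We do not treat the larger critical space of all distributions with bounded Fourier transform. For (\ref{nls}) we prove only the decay estimate, the Cauchy problem with a Dirac mass being ill-posed \cite{KPV01}.

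\section{Jost solutions and convolution operators on a half-line}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} the datum $u_0$ is a Schwartz function, possibly complex. The solution is then global and remains in the Schwartz class (see \cite{HKV} and the references there). We write $\la=\xi+i\eta$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$, and $|\cdot|$ is the Euclidean or operator norm. Set
\[
\s_3=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\quad
S=\begin{bmatrix}0&1\\ \nu&0\end{bmatrix},\quad
Q=\begin{bmatrix}0&u\\ \nu\ov u&0\end{bmatrix},\quad
\theta=\la x+2^{d-1}\la^dt .
\]
The two equations are the compatibility conditions \cite{AKNS} of
\begin{equation}
\Psi_x=(-i\la\s_3+Q)\Psi,\qquad \Psi_t=V\Psi,\label{lax}
\end{equation}
\[
V=\begin{cases}-2i\la^2\s_3+2\la Q+i\s_3(Q_x-Q^2),&d=2,\\
-4i\la^3\s_3+4\la^2Q+2i\la\s_3(Q_x-Q^2)+2Q^3-Q_{xx}+[Q_x,Q],&d=3.\end{cases}
\]
If $\Psi$ solves (\ref{lax}) at $\la$, then $S\ov\Psi$ solves it at $\ov\la$. Every vector solution of the first equation satisfies
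\begin{equation}
\pa_x\big(|\Psi_1|^2-|\Psi_2|^2\big)\ge\big(2\eta-(1-\nu)|u|\big)|\Psi|^2 .\label{mono}
\end{equation}

We recall some standard facts of direct scattering. For $\eta\ge0$ the system (\ref{lax}) has solutions $\Psi_-\sim\e^{-i\theta}(1,0)^T$ as $x\to-\infty$ and $\Psi_+\sim\e^{i\theta}(0,1)^T$ as $x\to+\infty$. The matrix
\[
\Gamma(x,t,\la):=[\Psi_-,\Psi_+]\,\e^{i\theta\s_3}=\begin{bmatrix}a_-&b_+\\ b_-&a_+\end{bmatrix}
\]
is holomorphic for $\eta>0$ and continuous for $\eta\ge0$. Its determinant $a(\la)=a_-(+\infty,t,\la)$ does not depend on $x,t$. As $\la\to\infty$, uniformly in $x$,
\begin{equation}
a_\pm=1+\mathcal O(\la^{-1}),\qquad b_+=\frac{u}{2i\la}+\mathcal O(\la^{-2}),\qquad b_-=-\frac{\nu\ov u}{2i\la}+\mathcal O(\la^{-2}).\label{asym}
\end{equation}
We use (\ref{asym}) only qualitatively. For $\eta<0$ we set $\Gamma(\la):=S\ov{\Gamma(\ov\la)}S^{-1}$.

At $t=0$ and for $\eta\geq0$ the Volterra series give
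\begin{equation}
|a|\le\cosh M,\qquad |a_\pm|+|b_\pm|\le\e^M,\qquad |b_\pm(y,0,\la)|\le\e^M\!\int\e^{-2\eta|y-z|}|u_0(z)|\,\d z .\label{volterra}
\end{equation}
At any time $\pa_x(|a_\pm|^2-\nu|b_\pm|^2)=\mp4\nu\eta|b_\pm|^2$. Hence, with equalities on the real axis,
\begin{equation}
|a_\pm|^2-|b_\pm|^2\ge1\quad(\nu=1),\qquad\qquad |a_\pm|^2+|b_\pm|^2\le1\quad(\nu=-1).\label{unit}
\end{equation}

\begin{defn}
For $M>0$ and $0<\delta\le1$, let $\MM(M,\delta)$ be the set of measures $\mu$ of total variation $\|\mu\|\le M$ which, if $\nu=-1$, also satisfy $|\mu|(I)\le\frac\pi2-\delta$ for every interval $I$ of length $\delta$.
\end{defn}

\begin{lemma}\label{lemmaa}
If $u_0\in\MM(M,\delta)$ then $|a|\ge c>0$ for $\eta\ge\kappa$, where $c$ and $\kappa$ depend only on $M,\delta$. If $\nu=1$ one can take $\kappa=0$, $c=1$. If $\nu=-1$ and $M<\pi/2$ one can take $\kappa=0$, $c=\e^{-M\tan M}$.
\end{lemma}
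{\bf Proof of Lemma \ref{lemmaa}.}
For $\nu=1$ use (\ref{unit}). Let $\nu=-1$ and $t=0$. The ratio $r=b_-/a_-$ vanishes at $-\infty$ and satisfies
\begin{equation}
r_x=2i\la r+\nu\ov u-ur^2,\qquad \pa_x\ln a_-=ur .\label{riccati}
\end{equation}
Thus $\vartheta=\arctan|r|$ obeys $\vartheta_x\le|u_0|-\eta\sin2\vartheta$, and $|a|\ge\exp(-M\sup|r|)$. This settles the case $M<\pi/2$.

In general, suppose that $\vartheta$ reaches $\frac\pi2-\frac\delta2$. Then there is an interval $I$ on which it passes from $\frac\delta4$ to $\frac\pi2-\frac\delta2$ while staying between these values, and
\[
\int_I|u_0|\ge\frac\pi2-\frac{3\delta}4+\eta|I|\sin\frac\delta2 .
\]
This forces $|I|>\delta$, and then $\eta<\kappa:=M/(\delta\sin\frac\delta2)$. So $|r|\le\cot\frac\delta2$ for $\eta\ge\kappa$.\QED

In the rest of this section $\nu=1$. For real $\la$ we have $\Psi_-=a\,S\ov{\Psi_+}+b\,\Psi_+$, where $b(\la)$ is a Schwartz function and $|a|^2-|b|^2=1$. In components this reads
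\begin{equation}
\ov{a_+}+\rho\,b_+=\frac{a_-}a,\qquad b_++\ov\rho\;\ov{a_+}=\ov{\Big(\frac{b_-}a\Big)},\qquad \rho:=\frac ba\,\e^{2i\theta}.\label{jump}
\end{equation}
Let $H^2_\pm\subset L^2(\R)$ be the Hardy spaces of the upper and lower half-planes, and $\PP_\pm$ the orthogonal projections on them. By (\ref{asym}) and (\ref{jump}), the pair $(f,g)=(\ov{a_+},b_+)$ solves the following Riemann--Hilbert problem.

\begin{shaded}
\begin{problem}\label{prob}
Find $f\in1+H^2_-$ and $g\in H^2_+$ such that $f+\rho g\in1+H^2_+$ and $g+\ov\rho f\in H^2_-$.
\end{problem}
\end{shaded}

The problem is governed by the Hankel operator $\mathcal H:=\PP_-\rho:H^2_+\to H^2_-$. After a Fourier transform and a reflection, $\mathcal H$ is an integral operator on $L^2(\R_+)$ whose kernel depends on the sum of the two variables. It is a compression of the multiplication by $\rho$, so that
\begin{equation}
\|\mathcal H\|\le\sup_\R\sqrt{1-|a|^{-2}}\le\tanh M<1\qquad\hbox{for all }x,t.\label{contraction}
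\end{equation}

\begin{example}
If $d=3$ and $u_0$ degenerates to a real Dirac mass, then $b/a$ becomes constant and $\mathcal H$ becomes a multiple of the convolution by the Airy function. In this case (\ref{contraction}) is the bound used in \cite[Thm.~5.1]{BC} to exclude poles.
\end{example}

We shall use (\ref{contraction}) in the form of a stability statement.

\begin{prop}\label{propstab}
Let $(f,g)$ solve Problem \ref{prob}. Let $f_0\in1+H^2_-$ and $g_0\in L^2(\R)$, and suppose that
\[
\PP_-g_0,\qquad \PP_-(f_0+\rho g_0-1),\qquad \PP_+(g_0+\ov\rho f_0)
\]
have $L^2$ norm at most $\eps$. Then $\|f-f_0\|_2\le3\eps/(1-\tanh M)$.
\end{prop}
{\bf Proof of Prop. \ref{propstab}.}
The differences $\wt f=f-f_0\in H^2_-$ and $\wt g=g-\PP_+g_0\in H^2_+$ satisfy
\[
\wt f+\mathcal H\wt g=\PP_-\rho\,\PP_-g_0-\PP_-(f_0+\rho g_0-1),\qquad \wt g+\mathcal H^*\wt f=-\PP_+(g_0+\ov\rho f_0).
\]
Hence $(1-\|\mathcal H\|)(\|\wt f\|_2+\|\wt g\|_2)\le3\eps$.\QED

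\section{Riemann--Hilbert problems at two different times and their comparison}\label{sec3}

In this section and the next we assume
\begin{equation}
1\le|t|\le\tau,\qquad |a(\la)|\ge c\quad\hbox{for }\eta\ge1;\label{normal}
\end{equation}
this will be arranged by scaling. The letter $C$ denotes constants depending only on $c$, $\tau$ and an upper bound for $M$. When $\nu=c=\tau=1$, each of them is at most $C_0\e^{C_0M}$ with $C_0$ absolute.

Fix $x_0\in\R$, let $|x-x_0|\le1$, and put
\[
y(\xi):=\begin{cases}x_0+4t\xi,&d=2,\\ x_0+12t\max(\xi^2-1,0),&d=3,\end{cases}
\qquad\qquad\varphi(\la):=\theta(x,t,\la)-\la\,y(\xi).
\]
The phase $\varphi$ is real on $\R$. Since $y(\xi)-\pa_\la\theta(x,t,\xi)$ is bounded, we have $|{\rm Im}\,\varphi|\le C$ in the strip $|\eta|\le1$.

Let $\mathcal T(y,\la)$ be the transfer matrix of (\ref{lax}) from $(y,0)$ to $(x,t)$; it is entire in $\la$. In the strip we define
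\[
W(\la):=\mathcal T(y(\xi),\la)\,\e^{i\varphi\s_3},\qquad
\wh\Gamma(\la):=\e^{-i\varphi\s_3}\,\Gamma(y(\xi),0,\la)\,\e^{i\varphi\s_3}.
\]
For $\eta\ge0$ the entries of $\wh\Gamma$ are denoted by $\wh a_\pm,\wh b_\pm$. The matrix $W$ is locally Lipschitz in the whole strip, and
\begin{equation}
\Gamma(x,t,\la)=W(\la)\wh\Gamma(\la),\qquad \det W=1,\qquad W(\ov\la)=S\ov{W(\la)}S^{-1}.\label{factor}
\end{equation}
In particular $|W(\la)^{-1}|=|W(\la)|=|W(\ov\la)|$. By (\ref{volterra}) we have $|\wh\Gamma|\le C$, so that
\begin{equation}
|W|\le C\,|\Gamma(x,t,\cdot)|\,/\,|a|\qquad(0\le\eta\le1).\label{Wbound}
\end{equation}
Write $\db=\frac12(\pa_\xi+i\pa_\eta)$. From $\pa_y\mathcal T=-\mathcal T(-i\la\s_3+Q(y,0))$ we find
\begin{equation}
\db W=WK,\qquad \db\wh\Gamma=-K\wh\Gamma\quad(\eta\ne0),\qquad K:=-\tfrac12y'(\xi)\,\e^{-i\varphi\s_3}Q(y(\xi),0)\,\e^{i\varphi\s_3}.\label{dbar}
\end{equation}

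All errors will be measured by the two functions
\[
p(\xi):=|y'(\xi)|\,|u_0(y(\xi))|,\qquad q(\xi):=\int\e^{-|y(\xi)-z|}|u_0(z)|\,\d z .
\]
The function $y$ is monotone on each half-line, and $|y'|\ge4$ for $|\xi|>1$. Together with (\ref{volterra}) this gives
\begin{equation}
\int_\R(p+q)\,\d\xi\le CM,\qquad |K|\le Cp,\qquad |\wh b_\pm|\le Cq\quad\hbox{for }\tfrac12\le\eta\le1 .\label{pq}
\end{equation}
Since $u_0(y(\xi))$ decays rapidly, (\ref{asym}) also shows that
\begin{equation}
\wh b_\pm=\mathcal O(\la^{-2})\qquad(\xi\to\pm\infty,\ 0\le\eta\le1).\label{bhat}
\end{equation}

We want to bound $W$ on the lines $|\eta|=1$, as well as the quantity
\[
\mathcal E(\xi):=\int_{-1}^1|W(\xi+i\eta)|^2\,\d\eta .
\]
Given points $\xi_n\in[3n+1,3n+2]$, $n\in\Z$, we cut the strip into the boxes $B_n=\{\xi_{n-1}\le\xi\le\xi_n,\ |\eta|\le1\}$ and set $p_n=\int_{\xi_{n-1}}^{\xi_n}p$. For $\nu=1$ we take $\xi_n=3n+1$; for $\nu=-1$ the points are chosen below. The results for the two signs are as follows.

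\begin{shaded}
\begin{theorem}\label{thmdef}
Let $\nu=1$. Then $|W|\le C$ on $|\eta|=1$, and $\mathcal E(\xi)\le C$ for all $\xi\in\R$.
\end{theorem}
\end{shaded}

\begin{shaded}
\begin{theorem}\label{thmfoc}
Let $\nu=-1$. One can choose the $\xi_n$, depending only on the function $a$, so that $|W|\le C$ on the boundary of every box. Moreover there is $p_*>0$, depending only on $M,c,\tau$, such that $\mathcal E\le C$ on $[\xi_{n-1},\xi_n]$ whenever $p_n\le p_*$.
\end{theorem}
\end{shaded}

Both proofs use the classical inequalities
\begin{equation}
|k(\la)|\le\eta^{-1/2}\|k\|_2,\qquad \int_0^\infty|k(\xi+i\eta)|^2\d\eta\le\|k\|_2^2,\qquad k\in H^2_+ .\label{FR}
\end{equation}
The second is the Fej\'er--Riesz inequality, or equivalently the $L^2$ boundedness of the Laplace transform.

\medskip\noindent
{\bf Proof of Thm. \ref{thmdef}.}
Write (\ref{jump}) at the point $(y(\xi),0)$, where the symbol equals $\rho\,\e^{-2i\varphi}$. It follows that $\wh a_\pm,\wh b_\pm$ satisfy (\ref{jump}) with the symbol $\rho$ of the point $(x,t)$. We correct them by a scalar factor. Let
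\[
D(\la):=\exp\Big(\frac1{i\pi}\int_\R\frac{\ln|\wh a_+(s)|}{s-\la}\,\d s\Big),\qquad\eta>0 .
\]
The density is locally Lipschitz and square integrable, with values in $[0,M]$. Hence $D$ is continuous up to $\R$, where $|D|=|\wh a_+|$. Moreover $1\le|D|\le\e^M$ and $D^{\pm1}\in1+H^2_+$. For $0\le\eta\le1$ define
\[
F_1:=\frac{\wh a_+\wh b_+}D,\qquad F_2:=\frac{\wh b_-\wh b_+}{aD},\qquad F_3:=\frac{D\,\wh b_-}{a\,\wh a_+}.
\]
On the real axis multiply the two jump relations by $\wh a_+/D=\ov D/\ov{\wh a_+}$, and use $a=\wh a_-\wh a_+-\wh b_-\wh b_+$. With $f_0:=\ov D$ and $g_0:=F_1$ we obtain
\begin{equation}
f_0+\rho g_0=D^{-1}+F_2,\qquad g_0+\ov\rho f_0=\ov{F_3}.\label{approx}
\end{equation}

We claim that $\|\PP_-F_j\|_2\le C$ for $j=1,2,3$. Recall that $|a|\geq1$ and $|\wh a_+|\ge1$. By (\ref{dbar}) and (\ref{pq}) we have $|\db F_j|\le Cp$, and $|F_j|\le Cq$ for $\eta\ge\frac12$. Let $\omega(\eta)$ be a smooth function equal to $1$ for $\eta\le\frac12$ and to $0$ at $\eta=1$. For $k\in H^2_+$, Stokes' formula (justified by (\ref{bhat})) and (\ref{FR}) give
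\[
\Big|\int_\R F_jk\,\d\xi\Big|=2\Big|\iint_{0<\eta<1}k\,\db(\omega F_j)\,\d\xi\,\d\eta\Big|
\le C\|k\|_2\int_\R(p+q)\,\d\xi\int_0^1\frac{\d\eta}{\sqrt\eta}\le C\|k\|_2 .
\]
The claim follows by duality.

By (\ref{approx}) and the claim, Prop. \ref{propstab} applies with $\eps=C$. Thus $a_+(x,t,\cdot)-D$ has norm at most $C$ in $H^2_+$. Since $|b_+|\le|a_+|$, the inequalities (\ref{FR}) bound the second column of $\Gamma(x,t,\cdot)$ pointwise on $\eta=1$, and in $L^2$ on each vertical segment $0<\eta<1$.

The function $-\ov u(-x,-t)$ is again a solution, and its coefficients $(a_+,b_+)$ at $(-x,-t)$ are the coefficients $(a_-,b_-)$ of $u$ at $(x,t)$. So the first column obeys the same bounds, and we conclude by (\ref{Wbound}).\QED

\noindent
{\bf Proof of Thm. \ref{thmfoc}.}
By (\ref{unit}) we have $|\Gamma|\le\sqrt2$ and $|a|\le1$, so (\ref{Wbound}) reads $|W|\le C/|a|$. For the first statement it suffices to find, in any interval $[l,l+1]$, a point $\xi$ such that $-\ln|a(\xi+i\eta)|\le C$ for all $0<\eta\le1$.

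Let $\la_j=s_j+ih_j$ be the zeros of $a$ in the upper half-plane; by (\ref{normal}), $h_j<1$. The canonical factorization of bounded analytic functions \cite{Duren} gives
\[
-\ln|a(\la)|=\int_\R\frac{\eta\,\d m(s)}{|\la-s|^2}+\sum_jG_j(\la),\qquad
G_j=\ln\Big|\frac{\la-\ov{\la_j}}{\la-\la_j}\Big|=\frac12\ln\Big(1+\frac{4\eta h_j}{|\la-\la_j|^2}\Big),
\]
with $m$ a positive measure. Put $\wt m=m+\sum h_j\delta_{s_j}$. Evaluating at $\la=l+2i$ we get $\int\langle s-l\rangle^{-2}\d\wt m\le C$.

If $|\la-\la_j|\ge h_j/2$ then $|\la-s_j|\le3|\la-\la_j|$, and hence $G_j\le18\eta h_j/|\la-s_j|^2$. Otherwise $G_j\le\ln(3h_j/|\xi-s_j|)$. Therefore
\[
\sup_{0<\eta\le1}\big(-\ln|a(\xi+i\eta)|\big)\le18\sup_{0<\eta\le1}\int\frac{\eta\,\d\wt m(s)}{|\la-s|^2}+\sum_j\ln_+\frac{3h_j}{|\xi-s_j|}.
\]
On $[l,l+1]$ the first term is bounded by $C$ in weak $L^1$, by the maximal inequality. The second has integral at most $6\,\wt m([l-3,l+4])\le C$. So the required point exists.

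For the second statement apply the Cauchy--Pompeiu formula in $B_n$:
\[
W(\la)=\frac1{2i\pi}\oint_{\pa B_n}\frac{W(\la')\,\d\la'}{\la'-\la}-\frac1\pi\int_{\xi_{n-1}}^{\xi_n}\d\xi'\int_{-1}^1\frac{(WK)(\la')\,\d\eta'}{\la'-\la}.
\]
The Cauchy integral maps $L^2$ of a line into $L^2$ of any parallel line with an absolute bound. By (\ref{FR}) the same is true for perpendicular lines. Hence the finite number $X=\sup_{(\xi_{n-1},\xi_n)}\mathcal E^{1/2}$ satisfies $X\le C+C_1p_nX$, and we take $p_*=1/(2C_1)$.\QED

\begin{remark}
The factor $D$ is an analog of the scalar function $\delta$ of the Deift--Zhou method \cite{DZ93}. Resolvent bounds in terms of $\|\rho\|_\infty$ are used in \cite{DZ03}, Hankel operators are applied to the KdV equation in \cite{GR}, and non-holomorphic extensions appear in \cite{DM,CP}. The extensions in those papers are built from the reflection coefficient and need its smoothness, that is, weights on $u_0$. The matrix $\wh\Gamma$ is built from the datum itself.
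\end{remark}

\section{Residue formul\ae\ and a priori estimates}\label{sec4}

Let $\gamma_\pm=\R\pm i$, oriented as the boundary of the strip, and let $E={\rm diag}(1,0)$. Consider the two projectors
\[
\Pi:=\Gamma(x,t,\la)\,E\,\Gamma(x,t,\la)^{-1}\quad(|\eta|\ge1),\qquad\qquad P:=WEW^{-1}\quad(|\eta|\le1).
\]
By (\ref{normal}) the first is holomorphic. It is essentially the diagonal Green's function used in \cite{HKV}. The second satisfies $\db P=W[K,E]W^{-1}$, which vanishes for $|\xi|<1$ if $d=3$. For $j=0$, and also for $j=1$ when $d=3$, define
\[
I_n^{(j)}:=\int_{(\gamma_+\cup\gamma_-)\cap B_n}(\Pi-P)\frac{\d\la}{\la^j}+2i\iint_{B_n}\db P\,\frac{\d\xi\,\d\eta}{\la^j}.
\]

\begin{prop}\label{propres}
We have
\begin{equation}
|I_n^{(j)}|\le C\int_{\xi_{n-1}}^{\xi_n}\frac{p+q}{\langle\xi\rangle^j}\,\d\xi\label{Ibound}
\end{equation}
and
\begin{equation}
\sum_n\big(I_n^{(0)}\big)_{12}=-\pi\,u(x,t),\qquad\qquad\sum_nI_n^{(1)}=2i\pi\big(E-P(0)\big).\label{residues}
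\end{equation}
\end{prop}
{\bf Proof of Prop. \ref{propres}.}
On $\gamma_\pm$ we have $\Pi-P=W[\wh\Gamma,E]\wh\Gamma^{-1}W^{-1}$. This is at most $Cq$ by (\ref{pq}) and Thms. \ref{thmdef}, \ref{thmfoc}. The area integral is at most $C\int_{\xi_{n-1}}^{\xi_n}p\,\mathcal E\,\langle\xi\rangle^{-j}\d\xi$. This proves (\ref{Ibound}) unless $\nu=-1$ and $p_n>p_*$.

In that case we use Stokes' formula instead. The area term equals $\oint_{\pa B_n}P\la^{-j}\d\la$, minus $2i\pi P(0)$ if $n=0$ and $j=1$. Now $W$ is bounded on $\pa B_n$, and it is unitary at $\la=0$ by (\ref{factor}). So the area term is at most $C\langle n\rangle^{-j}\le C\langle n\rangle^{-j}p_n/p_*$, and (\ref{Ibound}) follows again.

Let $R_N=\bigcup_{|n|\le N}B_n$. Let $Z$ be equal to $\Pi$ on the horizontal sides of $R_N$ and to $P$ on the vertical ones. By Stokes' formula,
\begin{equation}
\sum_{|n|\le N}I_n^{(j)}=\oint_{\pa R_N}Z\,\frac{\d\la}{\la^j}-2i\pi j\,P(0).\label{partial}
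\end{equation}
The horizontal sides can be replaced by large circular arcs, since $\Pi$ is holomorphic. By (\ref{asym}), in both half-planes,
\[
\Gamma E\Gamma^{-1}=E+\mathcal O(\la^{-1}),\qquad(\Gamma E\Gamma^{-1})_{12}=-\frac{u(x,t)}{2i\la}+\mathcal O(\la^{-2}).
\]
By (\ref{factor}) and (\ref{bhat}), $P=\Gamma E\Gamma^{-1}+\mathcal O(\la^{-2})$ in the strip. Letting $N\to\infty$ gives (\ref{residues}).\QED

\begin{shaded}
\begin{theorem}\label{thmu}
Under (\ref{normal}) we have $\|u(t)\|_\infty\le CM$. If $d=3$, then for $|x-x_0|\le1$ and every integer $N\ge2$
\begin{equation}
|u(x,t)-u(x_0,t)|\le C\Big(N^2|x-x_0|+\e^{-N}+\int_{|z-x_0|>N}|u_0(z)|\,\d z\Big).\label{modulus}
\end{equation}
\end{theorem}
\end{shaded}

\begin{shaded}
\begin{theorem}\label{thmw}
Let $d=3$, let $u_0\in\MM(M,\delta)$ be real, and set $w(x,t)=\int_{-\infty}^xu$. Without assuming (\ref{normal}), for $0<t\le T$ we have
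\begin{equation}
|u(x,t)|\le Ct^{-1/3},\qquad |w(x,t)-w(x,0)|\le C\,\Omega(x,t),\qquad\Omega(x,t):=\int\Big\langle\frac{x-z}{t^{1/3}}\Big\rangle^{-\frac12}|u_0(z)|\,\d z,\label{wbound}
\end{equation}
where $C$ depends only on $M,\delta,T$.
\end{theorem}
\end{shaded}

\noindent
{\bf Proof of Thm. \ref{thmu}.}
The first bound follows from Prop. \ref{propres} and (\ref{pq}).

For the second, keep $x_0$ fixed and let $x$ vary. Both $\Pi$ and $P=\mathcal TE\mathcal T^{-1}$ solve $Z_x=[-i\la\s_3+Q,Z]$, and $\oint_{\pa R_N}|Z|\,|\d\la|\le CN$. So for $j=0$ the $x$-derivative of (\ref{partial}) is at most $CN^2$. By (\ref{Ibound}) the remaining terms add up to at most $C\int_{|\xi|>N}(p+q)$. Since $|y(\xi)-x_0|\ge2N$ for $|\xi|>N$, this is bounded by the last two terms of (\ref{modulus}).\QED

\noindent
{\bf Proof of Thm. \ref{thmw}.}
The scaling (\ref{scaling}) replaces $a(\la)$ by $a(\la/h)$. Take $h=\min(t^{1/3},\kappa^{-1})$, with $\kappa$ as in Lemma \ref{lemmaa}. Then (\ref{normal}) holds at the rescaled time, with $\tau=\max(1,\kappa^3T)$. Thm. \ref{thmu} gives the first bound.

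Put $v=w(x,t)-w(x,0)$ and take $x_0=x$. At $\la=0$ we have $V=(2\nu u^3-u_{xx})S=w_tS$, so $W(0)=\e^{vS}$. Therefore $|P(0)-E|\ge|\sinh v|$ if $\nu=1$, and $|P(0)-E|\ge|\sin v|$ if $\nu=-1$. In the rescaled variables $\langle y(\xi)-x\rangle\le C\langle\xi\rangle^2$, and hence
\[
\int\frac{p+q}{\langle\xi\rangle}\,\d\xi\le C\int\langle x-z\rangle^{-\frac12}|u_0(z)|\,\d z .
\]
Since $h\le t^{1/3}$, Prop. \ref{propres} gives $|P(0)-E|\le C_1\Omega(x,t)$ in the original variables. This concludes the proof for $\nu=1$.

For $\nu=-1$ we have only obtained $|\sin v|\le C_1\Omega$. Note that $\Omega$ increases with $t$, while $v$ is continuous in $t$ and vanishes at $t=0$. Hence $|v|\le2C_1\Omega$ wherever $C_1\Omega\le\frac12$.

At any other $x$, the mass of $|u_0|$ within distance $Ct^{1/3}$ of $x$ is at least $1/(4C_1)$. By Fubini's theorem such points form an open set of measure at most $Ct^{1/3}$. Integrate $v_x=u(\cdot,t)-u_0$ from an endpoint of a component of this set. This gives $|v|\le C$ on the set, and there $C\le2CC_1\Omega$.\QED

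\section{Applications: dispersive decay and the Cauchy problem for measures}\label{sec5}

\begin{shaded}
\begin{theorem}\label{thmdecay}
Let $u$ solve (\ref{mkdv}) or (\ref{nls}) with a complex Schwartz datum, and let $M=\|u_0\|_{L^1}$. If $\nu=1$ then, with an absolute constant $C_0$,
\[
\|u(t)\|_{L^\infty}\le C_0\,\e^{C_0M}M\,|t|^{-1/d},\qquad t\ne0 .
\]
If $\nu=-1$ then (\ref{decay}) holds for $M<\pi/2$, and $\pi/2$ cannot be replaced by a larger number.
\end{theorem}
\end{shaded}

\noindent
{\bf Proof of Thm. \ref{thmdecay}.}
In both cases Lemma \ref{lemmaa} holds with $\kappa=0$. Rescale to $|t|=1$ and apply Thm. \ref{thmu} with $\tau=1$.

Now let $\nu=-1$, $u_0\ge0$ and $\frac\pi2<M<\frac{3\pi}2$. The function $a(i\eta)$ is real, equals $\cos M<0$ at $\eta=0$, and tends to $1$. So it vanishes at some $\eta_0>0$. At $\la=i\eta_0$ the solution $\Psi_-$ decays at both ends of the line, and (\ref{mono}) forces $\|u(t)\|_\infty\ge\eta_0$ for all $t$.\QED

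\begin{remark}
The threshold $\pi/2$ for the appearance of eigenvalues is due to Klaus and Shaw \cite{KS}. By approximation, Thm. \ref{thmdecay} extends to the solutions of \cite{HKV} with data in $L^1\cap H^s$, $s>-\frac12$.
\end{remark}

From now on $d=3$, and all solutions and measures are real.

\begin{defn}\label{defsol}
Let $\mu$ be a finite measure and $w_0(x)=\mu((-\infty,x])$. A {\bf solution} of (\ref{mkdv}) on $(0,T]$ with datum $\mu$ is a function $u=w_x$ such that
\begin{enumerate}
\item $w$ and $t^{1/3}u$ are bounded and continuous on $\R\times(0,T]$;
\item $w_t+w_{xxx}=2\nu w_x^3$ in the sense of distributions;
\item $w(\cdot,t)\to w_0$ in $L^1_{\rm loc}(\R)$ as $t\to0$.
\end{enumerate}
\end{defn}

We call $\mu$ {\bf admissible} if $\nu=1$, or if $\nu=-1$ and $|\mu(\{z\})|<\pi/2$ for every $z$. A sequence $\mu_j$ is {\bf tight} if $\sup_j|\mu_j|(\{|z|>R\})\to0$ as $R\to\infty$.

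\begin{shaded}
\begin{theorem}\label{thmmain}
Let $\mu$ be a finite real measure.
\begin{enumerate}
\item If $\mu$ is admissible, then for every $T>0$ there is exactly one solution on $(0,T]$ with datum $\mu$. If $\nu=1$ or $\|\mu\|<\pi/2$, it satisfies (\ref{decay}) with $M=\|\mu\|$.
\item If $\mu_j\in\MM(M,\delta)$ is a tight sequence and $\mu_j\to\mu$ as distributions, then the corresponding solutions converge locally uniformly on $\R\times(0,\infty)$ to the solution with datum $\mu$.
\item If $\mu$ is not admissible, there is no solution for any $T>0$.
\end{enumerate}
\end{theorem}
\end{shaded}

A measure is admissible exactly when it lies in some $\MM(M,\delta)$. Indeed, intervals of length $\delta\to0$ and mass larger than $\frac\pi2-\delta$ would accumulate at an atom of size at least $\frac\pi2$. Let $\varrho_\eps$ be a standard mollifier. For $\mu\in\MM(M,\delta)$ the smooth data
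\begin{equation}
u_0^j:=\varrho_{1/j}*\big(\mu|_{[-j,j]}\big)\label{smoothdata}
\end{equation}
form a tight sequence in $\MM(M,\delta)$, and their primitives converge to $w_0$ boundedly and almost everywhere.

We deal with uniqueness first. This requires a Lax pair for solutions that are merely continuous.

\subsection{The Lax pair of a continuous solution}

Let $u=w_x$ be any solution in the sense of Definition \ref{defsol}. In this subsection and the next, constants may depend on this solution and on $T$. Put
\[
\Sigma:=\e^{-wS}\s_3\,\e^{wS}=\s_3\e^{2wS},\qquad\hbox{so that}\qquad \Sigma^2=\1,\quad\Sigma S=-S\Sigma,\quad\Sigma_x=2u\Sigma S .
\]
At $t=0$ we define $\Sigma$ using $w_0$. For a smooth solution, the substitution $\Psi=\e^{wS}\chi$ turns (\ref{lax}) into $\chi_x=-i\la\Sigma\chi$, $\chi_t=\wt V\chi$, where
\[
\wt V=-4i\la^3\Sigma+4\la^2uS+2i\la(u_x\Sigma S-\nu u^2\Sigma).
\]
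For an arbitrary smooth $w$, a direct computation gives
\begin{equation}
\big[\pa_x+i\la\Sigma,\ \pa_t-\wt V\big]=-2i\la\,(w_t+w_{xxx}-2\nu w_x^3)\,\Sigma S .\label{curv}
\end{equation}
Using the equation in $x$ we can write the system without derivatives of $u$:
\begin{equation}
\chi_x=-i\la\Sigma\chi,\qquad\chi_t=(A\chi)_x+B\chi,\label{weaklax}
\end{equation}
\[
A=2i\la u\Sigma S,\qquad B=-4i\la^3\Sigma+6\la^2uS-6i\nu\la u^2\Sigma .
\]
In this form it makes sense, as distributions, for continuous $u$ and $\chi$. If $\chi$ solves (\ref{weaklax}) at $\la$, then $S\chi$ solves it at $-\la$ and $S\ov\chi$ solves it at $\ov\la$.

\begin{lemma}\label{lemmalax}
Every solution of $\chi_x=-i\la\Sigma\chi$ at $t=0$ extends uniquely to a continuous solution of (\ref{weaklax}) on $\R\times[0,T]$. For fixed $\chi(0,0)$ the extension is entire in $\la$. Moreover:
\begin{enumerate}
\item for all $x,t,\la$,
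\begin{equation}
\e^{-C(1+|\la|^3t)}|\chi(x,0)|\le|\chi(x,t)|\le\e^{C(1+|\la|^3t)}|\chi(x,0)|;\label{growth}
\end{equation}
\item the determinant of two solutions is constant, and so is $|\chi_1|^2-\nu|\chi_2|^2$ for real $\la$;
\item let $\Psi=\e^{wS}\chi$ and $r=\Psi_2/\Psi_1$. Where $t>0$ and $\Psi_1\ne0$ we have $r_x=2i\la r+u(\nu-r^2)$ and, as distributions,
\begin{equation}
\pa_t\ln(\e^{i\theta}\Psi_1)=-6i\la\,ur_x+u^3r(3\nu-r^2)+3\pa_x\Big(ur_x-\tfrac12u^2(\nu-r^2)\Big)-\pa_x^2(ur).\label{flux}
\end{equation}
\end{enumerate}
\end{lemma}
{\bf Proof of Lemma \ref{lemmalax}.}
Let $|\la|\le R$ and $x_1\in\R$. Choose a smooth $\zeta\ge0$ with $\int\zeta=1$ and $\int|\zeta'|\le CR$, supported within a small multiple of $1/R$ from $x_1$. Since $\Sigma$ is bounded, the equation in $x$ has a unique fundamental matrix $Y(x,t)$ with $\int\zeta Y\d x=\1$, and $Y^{\pm1}$ are bounded on the support of $\zeta$. By condition 3 of Definition \ref{defsol}, $Y$ is continuous up to $t=0$.

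Any continuous solution of (\ref{weaklax}) must be of the form $\chi=Yk(t)$, with
\begin{equation}
k'(t)=\Big(\int(\zeta B-\zeta'A)\,Y\,\d x\Big)k(t).\label{ode}
\end{equation}
The coefficient is at most $C(R^3+Rt^{-2/3})$, and its integral over $(0,t)$ is at most $C(1+R^3t)$. This gives uniqueness. It also gives (\ref{growth}), on taking $R=|\la|$ and $x_1=x$ (the case $\la=0$ is trivial).

Conversely, define $\chi=Yk$ by (\ref{ode}); it is holomorphic in $|\la|<R$. Let $w^\eps$ be the mollification of $w$ in $x$. It is of class $C^1$ in $t>0$ together with its $x$-derivatives, and
\[
w^\eps_t+w^\eps_{xxx}-2\nu(w_x^\eps)^3=2\nu\big(\varrho_\eps*u^3-(\varrho_\eps*u)^3\big)\longrightarrow0
\]
locally uniformly for $t>0$. Fix $t_0>0$ and repeat the construction on $[t_0,T]$ with $w^\eps$, starting from $k^\eps(t_0)=k(t_0)$. Then $\chi^\eps\to\chi$ locally uniformly. Consider the defect
\[
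\Delta^\eps:=\chi^\eps_t-\wt V^\eps\chi^\eps=\chi_t^\eps-(A^\eps\chi^\eps)_x-B^\eps\chi^\eps .
\]
By (\ref{ode}) we have $\int\zeta\Delta^\eps\d x=0$. By (\ref{curv}) we have $(\pa_x+i\la\Sigma^\eps)\Delta^\eps\to0$ locally uniformly. Hence $\Delta^\eps\to0$ locally uniformly, and $\chi$ solves (\ref{weaklax}).

It follows that $\Psi^\eps=\e^{w^\eps S}\chi^\eps$ solves the first equation in (\ref{lax}), with potential $w^\eps_x$, exactly, and the second one up to an error that tends to zero locally uniformly. The coefficients are traceless, so determinants are constant in the limit. Applying this to $\chi$ and $S\ov\chi$ completes the proof of 2.

For a smooth solution of (\ref{lax}) we have
\[
\pa_t\ln(\e^{i\theta}\Psi_1)=-2i\nu\la u^2+(4\la^2u+2i\la u_x+2\nu u^3-u_{xx})\,r .
\]
Insert the following identities, which use only the equation for $r_x$:
\begin{gather*}
2i\la r=r_x-u(\nu-r^2),\qquad u_xr=(ur)_x-ur_x,\\
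u_{xx}r=(ur)_{xx}-2(ur_x)_x+2i\la ur_x+\tfrac12\big(u^2(\nu-r^2)\big)_x-u^2rr_x .
\end{gather*}
The result is (\ref{flux}). For $\Psi^\eps$ the same computation holds with a vanishing error. Since $r_x$ is a polynomial in $u$ and $r$, every term passes to the limit.\QED

\subsection{Uniqueness}

\begin{prop}\label{propuniq}
For an admissible datum there is at most one solution on $(0,T]$.
\end{prop}
{\bf Proof of Prop. \ref{propuniq}.}

\noindent{\bf Jost solutions.} Consider the Jost solutions of the data (\ref{smoothdata}) at $x=t=0$. They are uniformly bounded on $\eta\ge0$. They are also equicontinuous there: by the Volterra series, cutting the datum off outside $[-R,R]$ changes them by at most $C\int_{|z|>R}|u_0^j|$, and after the cutoff their $\la$-derivatives are at most $CR$.

Passing to a subsequence in the gauge $\chi$, we obtain solutions $\chi_\pm(x,0,\la)$ of $\chi_x=-i\la\Sigma\chi$. They are holomorphic for $\eta>0$ and continuous for $\eta\ge0$. By (\ref{volterra}) and Lemma \ref{lemmaa},
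\[
|\chi_\pm(x,0,\la)|\le C\e^{\mp\eta x},\qquad\qquad a:=\det[\chi_-,\chi_+]\ \hbox{ satisfies }\ c\le|a|\le C\ \hbox{ for }\eta\ge\kappa .
\]
In particular $|\chi_\pm(x,0,\la)|\ge C^{-1}\e^{\mp\eta x}$ for $\eta\ge\kappa$. Recall that $\kappa=0$ if $\nu=1$.

Given a solution $u$, extend $\chi_\pm$ by Lemma \ref{lemmalax}. For $t>0$ define $\Gamma=\e^{wS}[\chi_-,\chi_+]\e^{i\theta\s_3}$, with entries $a_\pm,b_\pm$ as before. Then $\det\Gamma=a$, and $|a_\pm|^2-\nu|b_\pm|^2=1$ on $\R$. By (\ref{growth}), uniformly in $x$,
\begin{equation}
|a_\pm|+|b_\pm|\le\e^{C(1+|\la|^3t)}\quad(\eta\ge0),\qquad |a_\pm|+|b_\pm|\ge\e^{-C(1+|\la|^3t)}\quad(\eta\ge\kappa).\label{crude}
\end{equation}

Let $U(t)=\|u(t)\|_\infty$ and $\eta>\max(\kappa,2U(t))$. The solution $\e^{wS}\chi_-$ decays as $x\to-\infty$, so (\ref{mono}) shows that $r=b_-/a_-$ satisfies $|r|<1$. If $\nu=1$ this is true for all $\eta>0$. Integrating the equation for $r_x$ we find
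\begin{equation}
r(x)=\int_{-\infty}^x\e^{2i\la(x-z)}\,u\,(\nu-r^2)\,\d z,\qquad\qquad|r|\le U(t)/\eta .\label{rsmall}
\end{equation}
The same statements hold for $b_+/a_+$, with the integration starting from $+\infty$.

\medskip
\noindent{\bf Growth along rays.} Fix $(x,t)$ with $t>0$. We claim that
\begin{equation}
\ln|a_\pm(x,t,\la)|=o(|\la|)\quad\hbox{as }\la\to\infty\hbox{ along any ray in }\eta>0.\label{rays}
\end{equation}
Since $U(s)\le Cs^{-1/3}$, there is $s_0=C|\la|^{-3}$ such that (\ref{rsmall}) holds at all times $s\in[s_0,t]$. At these times $|r_x|\le CU(s)$. For fixed $s$, the continuity of $u$ and (\ref{rsmall}) give $2i\la r\to-\nu u$, so that $r_x\to0$ pointwise.

Take a fixed test function $\zeta$ of integral one, and put $L(s)=\int\zeta(z)\ln|a_-(z,s,\la)|\,\d z$. By (\ref{crude}) and $|r|<1$ we have $L(s_0)=\mathcal O(1)$. By (\ref{flux}),
\[
|L'(s)|\le C|\la|\,s^{-2/3}\quad\hbox{on }[s_0,t],\qquad\qquad L'(s)=o(|\la|)\quad\hbox{for each fixed }s .
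\]
Dominated convergence gives $L(t)=o(|\la|)$. Since $\pa_x\ln a_-=ur$ is bounded at time $t$, this proves (\ref{rays}) for $a_-$. For $a_+$ apply the same argument to $S\chi_+$, which solves (\ref{weaklax}) at $-\la$.

\medskip
\noindent{\bf Boundedness.} Let $F=a_\pm$ if $\nu=-1$, and $F=1/a_\pm$ if $\nu=1$. Then $F$ is holomorphic for $\eta>0$ and continuous up to $\R$, where $|F|\le1$. By (\ref{crude}) it is at most $\e^{C(1+|\la|^3)}$.

By (\ref{rays}), for each $\eps>0$ the function $F\e^{i\eps\la}$ is bounded on the rays $\arg\la=0,\frac\pi4,\frac\pi2,\frac{3\pi}4,\pi$. Apply the Phragm\'en--Lindel\"of principle in the four sectors, whose opening is less than $\frac\pi3$, and then in the half-plane. Letting $\eps\to0$ we get $|F|\le1$.

For large $\eta$ we have $|b_\pm|\le\frac12|a_\pm|$, and hence $\frac34|a_-a_+|\le|a|\le C$. For either sign we conclude that $\Gamma(x,t,\cdot)$ and its inverse are bounded in some half-plane $\eta\ge\eta_1$.

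\medskip
\noindent{\bf Liouville's theorem.} Let $\wt u=\wt w_x$ be a second solution, with Jost matrix $\wt\Gamma$ built from the same $\chi_\pm(\cdot,0,\la)$. Let $X,\wt X$ be the fundamental matrices of the two systems (\ref{weaklax}), equal to $\1$ at $x=t=0$. Then $\wt\Gamma=G\,\Gamma$, where
\[
G(\la):=\e^{\wt wS}\,\wt XX^{-1}\,\e^{-wS}.
\]
The function $G$ is entire of order at most $3$, and $G(-\la)=SG(\la)S^{-1}$. By the previous step it is bounded outside a horizontal strip. By the Phragm\'en--Lindel\"of principle it is bounded in the strip as well. Hence $G\equiv G(0)=\e^{(\wt w-w)S}$.

The first column of $\wt\Gamma=G\Gamma$ gives $G_{21}+G_{22}r=\wt r\,(G_{11}+G_{12}r)$. Letting $\eta\to\infty$ and using (\ref{rsmall}) we find $G_{21}=0$. So $\sinh(\wt w-w)=0$ if $\nu=1$, and $\sin(\wt w-w)=0$ if $\nu=-1$. By continuity $\wt w-w$ is constant on $\R\times(0,T]$, and thus $\wt u=u$.\QED

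\begin{remark}\label{remmod}
The initial condition entered the proof only through the matrix $\Sigma$ at $t=0$. If $\nu=-1$, the conclusion that $\wt w-w$ is constant therefore remains valid when the initial value of $\wt w$ differs from $w_0$ by a function with values in $\pi\Z$.
\end{remark}

\begin{remark}
The last step is in the spirit of Bennewitz's proof of the Borg--Marchenko theorem \cite{Ben}. For the KdV equation, uniqueness of bounded solutions was proved by a different argument in \cite{CKV}.
\end{remark}

\subsection{Existence, continuous dependence and Painlev\'e II}

{\bf Proof of Thm. \ref{thmmain}.}

\noindent{\bf Existence.} Let $u^j=w^j_x$ be the Schwartz solutions with data (\ref{smoothdata}). By Thm. \ref{thmw}, the functions $w^j$ and $t^{1/3}u^j$ are uniformly bounded on $\R\times(0,T]$. Integrating (\ref{wbound}) over an interval $I$ gives
\begin{equation}
\int_I|w^j(x,t)-w^j(x,0)|\,\d x\le C|I|^{1/2}\,t^{1/6}.\label{trace}
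\end{equation}
By (\ref{modulus}), scaling and tightness, the $u^j$ are equicontinuous in $x$ on compact subsets of $\R\times(0,\infty)$. By the equation, for each $\eps$ the functions $\varrho_\eps*u^j$ and $\varrho_\eps*w^j$ are uniformly Lipschitz in $t$ on such sets. So $u^j$ and $w^j$ are equicontinuous there in both variables.

A subsequence therefore converges locally uniformly. The limit satisfies conditions 1 and 2 of Definition \ref{defsol}, and it satisfies condition 3 by (\ref{trace}). It is unique by Prop. \ref{propuniq}, and it inherits (\ref{decay}) from Thm. \ref{thmdecay}.

\medskip
\noindent{\bf Continuous dependence.} The limit $\mu$ is admissible, by lower semicontinuity of the total variation on open intervals. By Helly's theorem and tightness, the primitives of $\mu_j$ converge to $w_0$ in $L^1_{\rm loc}$. The smooth approximations (\ref{smoothdata}) of all the $\mu_j$ together form a tight family in $\MM(M,\delta)$. So the bounds and the moduli of continuity found above hold for the solutions with data $\mu_j$, uniformly in $j$. Every subsequential limit is a solution with datum $\mu$, and we conclude by uniqueness.

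\medskip
\noindent{\bf Non-existence.} Let $\nu=-1$, and suppose that $u=w_x$ is a solution whose datum $\mu$ is not admissible.

Assume first that no atom of $\mu$ has mass in $\frac\pi2+\pi\Z$. Subtracting multiples of $\pi$ from finitely many atoms, we obtain an admissible measure $\wt\mu\ne\mu$. By Remark \ref{remmod}, $u$ coincides with the solution with datum $\wt\mu$. Letting $t\to0$ gives $\mu=\wt\mu$, a contradiction.

Assume now that $\mu(\{0\})\in\frac\pi2+\pi\Z$, after a translation. At $t=0$ the one-sided limits of $\Sigma$ satisfy $\Sigma(0+)=-\Sigma(0-)$. Take $\la=i\eta$, and let $\chi(0,0)$ be a unit vector fixed by $\Sigma(0-)$. As $\eta\to\infty$ we have $\chi(z/\eta,0)\to\e^{-|z|}\chi(0,0)$ for every $z$.

Choose $s_0=C\eta^{-3}$ so that $\|u(s_0)\|_\infty\le\eta/2$, and let $\Psi=\e^{wS}\chi$ at time $s_0$. Fix $R\ge1$. By (\ref{growth}), for large $\eta$,
\[
|\Psi(0)|\ge C^{-1},\qquad|\Psi(\pm R/\eta)|\le C\e^{-R},
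\]
with $C$ independent of $R$. On the other hand (\ref{mono}) and $|\Psi_x|\le2\eta|\Psi|$ give
\[
|\Psi(R/\eta)|^2+|\Psi(-R/\eta)|^2\ge\eta\int_{-1/\eta}^{1/\eta}|\Psi|^2\d x\ge\e^{-4}|\Psi(0)|^2 .
\]
These inequalities are incompatible for large $R$.\QED

\begin{cor}\label{corPII}
Let $\mu$ be a finite measure, with $\|\mu\|<\pi/2$ if $\nu=-1$, and let $\alpha=\mu(\R)$. Then, locally uniformly in $s\in\R$,
\[
\lim_{t\to\infty}(3t)^{1/3}\,u\big((3t)^{1/3}s,\,t\big)=U_\alpha(s).
\]
Here $U_\alpha$ depends only on $\alpha$, and it is a bounded, pole-free solution of the Painlev\'e II equation
\[
U''=sU+2\nu U^3 .
\]
\end{cor}
{\bf Proof of Cor. \ref{corPII}.}
By uniqueness, the solution with datum $\alpha\delta_0$ is invariant under (\ref{scaling}). So its primitive $w$ is a function of $s=x/(3t)^{1/3}$ alone; call $U_\alpha$ the derivative of this function. Condition 1 of Definition \ref{defsol} says that $U_\alpha$ is bounded, and condition 2 is the stated equation.

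The data of the solutions $h\,u(hx,h^3t)$, $h\ge1$, form a tight family in a fixed class $\MM(M,\delta)$. They tend to $\alpha\delta_0$ as $h\to\infty$. Apply part 2 of Thm. \ref{thmmain} at the time $\frac13$.\QED

\begin{remark}
For $\nu=-1$ the function $2u$ is the curvature of a plane curve with unit tangent $\e^{2iw}$, moving by the flow that Goldstein and Petrich \cite{GP} derived for the boundary of a vortex patch. An atom of mass $\alpha$ is a corner with turning angle $2\alpha$, and $|\alpha|=\pi/2$ is a cusp. Thus Thm. \ref{thmmain} covers every infinite curve of finite total curvature without cusps. A single corner between two half-lines is the self-similar situation studied in \cite{PV}.
\end{remark}

\end{document}
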